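\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[all]{xy}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\calC{\mathscr{C}}
\def\calD{\mathscr{D}}
\def\calG{\mathscr{G}}
\def\calK{\mathscr{K}}
\def\calL{\mathscr{L}}
\def\calM{\mathscr{M}}
\def\calN{\mathscr{N}}
\def\calS{\mathscr{S}}
\def\bcalD{\overline{\calD}}
\def\bConf{\overline{C}}
\def\bW{\overline{W}}
\def\GC{\mathsf{GC}}
\def\Diff{\mathrm{Diff}}
\def\wBDiff{\widetilde{B\Diff}}
\def\Emb{\mathrm{Emb}}
\def\Map{\mathrm{Map}}
\def\Der{\mathrm{Der}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\Int{\mathrm{Int}\,}
\def\Vol{\mathrm{Vol}}
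\def\Otm{\Omega_{\mathrm{tm}}}
\def\dcon{\delta_{\mathrm{con}}}
\def\dcut{\delta_{\mathrm{cut}}}
\def\ve{\varepsilon}

\title[Graph homology and $\Diff(D^d,\partial)$]{Kontsevich's graph homology and the rational homotopy groups of $\Diff(D^d,\partial)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $d\geq 6$, Kontsevich's configuration space integrals map the real homotopy groups of the classifying space of framed $(D^d,\partial)$-bundles onto the whole graph homology. There is no condition on the valences or on the size of the graphs. For even $d\geq 6$ we also determine the kernel, and thus express every group $\pi_j(B\Diff(D^d,\partial))\otimes\Q$ in terms of graph homology. The surjectivity for trivalent graphs is due to Watanabe.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Introduction}\label{s:intro}

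Let $\calG$ be Kontsevich's graph complex over $\R$ for the parity of $d$. It is spanned by the connected graphs without self-loops whose vertices have valence at least 3. For a graph with $v$ vertices and $e$ edges put $k=e-v$ and $\ell=2e-3v$ (the excess). As in \cite{Wa3}, $P_kH_\ell(\calG)$ is the corresponding part of the graph homology. Let $\GC$ be the chain complex dual to $\calG$, graded by $(d-1)e-dv=(d-3)k+\ell$. Let $\wBDiff(D^d,\partial)$ be the base component of the classifying space of framed $(D^d,\partial)$-bundles. Kontsevich's characteristic classes (\cite{Ko1}, \cite[\S 2]{Wa3}) define linear maps
\[ Z\colon \pi_j(\wBDiff(D^d,\partial))\otimes\R\to H_j(\GC)=\bigoplus_{(d-3)k+\ell=j}P_kH_\ell(\calG). \]
The main theorem of \cite{Wa3} says that for even $d\geq 4$ the component $Z_k$ of $Z$ in the trivalent summand $P_kH_0(\calG)$ is onto. We prove the following.

\begin{Thm}[Proof in \S\ref{s:main}]\label{thm:main}
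Let $d\geq 6$.
\begin{enumerate}
\item $Z$ is an epimorphism for every $j$.
\item If $d$ is even, then for every $j\geq 1$, $Z$ induces an epimorphism
\[ \pi_j(B\Diff(D^d,\partial))\otimes\R\to \bigoplus_{(d-3)k+\ell=j}P_kH_\ell(\calG). \]
Its kernel is one dimensional for $j=d-1,\,d+3,\,d+7,\ldots$ and is zero for all other $j$.
\end{enumerate}
\end{Thm}

\begin{Rem}
The trivalent part of (1) is due to Watanabe (\cite{Wa1,Wa2,Wa3}). For higher excess, Botvinnik and Watanabe (\cite{BW}) realize graphs of excess at most $\mu$ by chains when $d$ is even and $d\geq 2\mu^2+8\mu+10$. They announce that for large $d$ Kontsevich's classes detect the resulting homology classes of excess less than $\mu$. In a fixed dimension this concerns only boundedly many values of $\ell$.

For even $d\geq 6$, Kupers and Randal-Williams (\cite{KRW1}) computed $\pi_j(B\Diff(D^d,\partial))\otimes\Q$ for $j\leq 2d-10$ and for $j$ outside certain bands, which they narrowed in \cite{KRW2}. In a fixed dimension the bands contain all large $j$. The exceptional degrees in (2) are those of the Pontryagin--Weiss classes (\cite{We,KRW1,KK}). That graph homology should account for the bands is a known expectation; see \cite{RW}.
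\end{Rem}

\begin{Rem}
We obtain nothing new for $d=4,5$. The proof uses embedding calculus for handles of index $\lceil d/2\rceil$, and so needs $\lceil d/2\rceil\leq d-3$.
\end{Rem}

\begin{Cor}
Let $d\geq 6$. Kontsevich's classes embed the free graded commutative algebra on $H^*(\calG)$ in $H^*(\wBDiff(D^d,\partial);\R)$. If $d$ is even, then $H^*(B\Diff(D^d,\partial);\R)$ is isomorphic to the free graded commutative algebra on $H^*(\calG)$ and one generator in each of the degrees $d-1,d+3,d+7,\ldots$.
\end{Cor}
\begin{proof}
Both spaces are connected $H$-spaces under boundary connected sum. Hence they are rationally products of Eilenberg--MacLane spaces, and Theorem~\ref{thm:main} applies.
\end{proof}

We will use the following vanishing theorem, which holds for both parities (\cite{Wi1}, \cite[Appendix~A]{CILW}):
\begin{equation}\label{eq:vanishing}
P_kH_\ell(\calG)=0\quad\mbox{for $k\geq 2$ and $\ell>k-2$}.
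\end{equation}

\begin{Cor}
Let $d\geq 6$ be even.
\begin{enumerate}
\item For $k<d$, Watanabe's epimorphism $Z_k$ is an isomorphism if $k\not\equiv 3$ mod $4$, and has one dimensional kernel otherwise.
\item For $w\geq 3$, the dimension of $\pi_{(d-2)w-d}(B\Diff(D^d,\partial))\otimes\Q$ is at least that of the weight $w$ part of the free Lie algebra on generators of weights $3,5,7,\ldots$. In particular it grows at least exponentially in $w$.
\end{enumerate}
\end{Cor}
\begin{proof}
For even $d$ there are no nonzero graphs with $k=1$. So by (\ref{eq:vanishing}) we have $H_{(d-3)k}(\GC)=P_kH_0(\calG)$ for $k<d$, and (1) follows. By \cite{Wi1}, $P_{w-1}H_{w-3}(\calG)$ is the weight $w$ part of the Grothendieck--Teichm\"uller Lie algebra. This Lie algebra contains the free one in (2) by \cite{Br}.
\end{proof}

For example, the class of the wheel with five spokes ($w=5$), which \cite{BW} treats for $d\geq 34$, is realized for all even $d\geq 6$.

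We do not construct bundles by surgery on graphs. Let $W$ be the connected sum of $\R^d$ with $g$ copies of $S^{\lfloor d/2\rfloor}\times S^{\lceil d/2\rceil}$, and let $W_0\subset W$ be a compact core. The complements of a family of embeddings $W_0\to W$ essentially form a disk bundle. We show that configuration space integrals identify the real homotopy groups of the space of such framed embeddings with the homology of a complex of graphs, and that for large $g$ every class of $H_*(\GC)$ comes from this complex.

\subsection{Contents of the paper}
There are three steps.
\begin{enumerate}
\item[(i)] In \S\ref{s:csi} we set up configuration space integrals for $W$-bundles. In \S\ref{s:spaces} we organize them into a map $\Phi$ from a moduli space of bundles to a space of systems of differential forms.
\item[(ii)] In \S\ref{s:main} we state four propositions about $\Phi$ and its target, and deduce Theorem~\ref{thm:main}.
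\item[(iii)] The four propositions are proved in \S\ref{s:comparison}, \S\ref{s:normalization} and \S\ref{s:graphs}.
\end{enumerate}
Appendix~\ref{s:tame} treats the regularity of fiber integrals near corners.

\subsection{What is taken from earlier work}
The study of disks through self-embeddings of such manifolds is due to Weiss (\cite{We}) and Kupers--Randal-Williams (\cite{KRW1}). The computation of the cohomology of framed Torelli spaces in \cite{KRW1} is an essential input for Theorem~\ref{thm:main}(2), though not for (1). The graph algebras of \S\ref{s:csi} are a variant of those of Kontsevich, Lambrechts--Voli\'c and Campos--Willwacher (\cite{Ko2,LV,CW}). Proposition~\ref{prop:comparison} is a version of the graphical descriptions of embedding spaces by Arone--Turchin, Fresse--Turchin--Willwacher and Willwacher (\cite{AT,FTW,Wi2}). We prove it because we need the isomorphism to be given by integrals in families. Proposition~\ref{prop:vacuum} is a version of results of Felder--Naef--Willwacher and Brun--Willwacher (\cite{FNW,BrW}). The idea of normalizing propagators goes back to Kuperberg--Thurston (\cite{KT}). The new points are the assembly of these tools into one map of fiber sequences, and Propositions~\ref{prop:normalization} and \ref{prop:injective}, which recognize Kontsevich's classes in that map.

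\subsection{Notations and conventions}
\begin{enumerate}
\item[(a)] From now on $d\geq 6$, $p=\lfloor d/2\rfloor$ and $q=d-p$. Thus $3\leq p\leq q\leq d-3$.
\item[(b)] Coefficients are real, and $\pi_j^\R=\pi_j\otimes\R$. A cdga is a commutative differential graded algebra. Its realization $\langle A\rangle$ has the cdga maps $A\to\Omega^*(\Delta^r)$ as $r$-simplices.
\item[(c)] $\Vol$ is the rotation invariant form of volume 1 on $S^{d-1}$. A form \emph{vanishes on} a face if its pullback to the face is zero.
\item[(d)] Signs written $\pm$ in formulas for graphs are the Koszul signs of the corresponding integrals, as in \cite{LV,CW}.
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Configuration space integrals for $W$-bundles}\label{s:csi}

\subsection{Compactifications and tame forms}
Let $\mathbf e=(1,0,\ldots,0)\in\R^d$. We form $W=\R^d\#(S^p\times S^q)^{\# g}$ by taking the connected sum inside the unit ball about $3\mathbf e$. Let $W_0$ be the compact manifold that replaces this ball. It has handles of indices $0,p,q$ only. Let $D\subset W$ be the unit ball about $-3\mathbf e$. Put $H=\widetilde H^*(W)$, and let $a_i,b_i$ $(1\leq i\leq g)$ be the basis dual to the spheres $S^p\times *$ and $*\times S^q$ of the summands.

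For a finite set $S$, let $\bConf_S(W)$ be the compactification of the configuration space $C_S(W)$ obtained from $W\cup\{\infty\}$ as in \cite{AS} and \cite[\S 2.3]{Wa3}. For one point it is $\bW=W\cup S^{d-1}$. Its codimension 1 faces $\partial_A$ are indexed by the subsets $A\subset S\sqcup\{\infty\}$ with $|A|\geq 2$. Let $\bConf^*_A$ be the compactification of $C_A(\R^d)$ modulo translations and dilations. If $\infty\in A$, then $\partial_A=\bConf_{S-A}(W)\times\bConf_A^*$. If $\infty\notin A$, then a framing of $W$ identifies $\partial_A$ with $\bConf_{S/A}(W)\times\bConf^*_A$. We require of a framing that its matrix in the Euclidean coordinates of the end extends smoothly to $\partial\bW$.

Fiber integrals along forgetful maps need not be smooth at the boundary, so we use a larger class of forms. Below, $B$ is a simplex or a compact manifold of parameters.

\begin{Prop}[Proof in Appendix~\ref{s:tame}]\label{prop:tame}
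For a manifold with corners $X$ there is a cdga $\Otm^*(B\times X)$ of \emph{tame} forms. They are smooth on $B\times\Int X$, they include the smooth forms on $B\times X$, and they have the following properties.
\begin{enumerate}
\item Tame forms can be restricted to faces. They can be pulled back by projections, forgetful maps, families of open embeddings, and smooth maps of $B$.
\item Let $Y$ be a union of codimension 1 faces of $B\times X$. Compatible tame forms on these faces extend to $B\times X$. The tame forms vanishing on $Y$ give a fine resolution of the constant sheaf on the complement of $Y$, extended by zero. Both statements also hold for smooth forms.
\item Integration along the fibers of $\bConf_{S\sqcup T}(W)\to\bConf_S(W)$ or of $\bConf^*_{S\sqcup T}\to\bConf^*_S$ preserves tameness and satisfies the Stokes formula. The restriction of such an integral to $\partial_A$ is the sum over $T'\subset T$ of the integrals along the fibers of $\partial_{A\sqcup T'}\to\partial_A$.
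\end{enumerate}
\end{Prop}

\subsection{Propagator systems}\label{ss:propagator}
We first deform the standard propagator of $\R^d$ into one of bounded range. This will be needed in \S\ref{s:normalization}.

Put $u_0(x)=x_1/\sqrt{1+|x|^2}$. This function is smooth on the compactification of $\R^d$, and is less than $-1/2$ on $D$. We transfer it to $\bW$, giving it values greater than $1/2$ on $W_0$. Fix a number $M\geq 6$ and a smooth nondecreasing function $h\colon\R\to[0,M]$ that is $0$ on $(-\infty,-1/2]$ and $M$ on $[1/2,\infty)$. Put
\[ \rho=h\circ u_0,\qquad V_-=\{\rho<2\},\qquad V_+=\{\rho>M-2\}. \]
The sets $V_\pm$ are open in $\bW$. We have $V_-\cap W\cong\R^d$ and $V_+\cap W\cong W$.

Let $\phi\colon\bConf_2(\R^d)\to S^{d-1}$ be the smooth extension of $(y-x)/|y-x|$ (\cite[\S 2.3]{Wa3}). Take a smooth even function $\chi\geq 0$ with $\chi(0)=1$ and with support in $[-1,1]$. For $t\in[0,1]$ let $\psi_t(x,y)\in S^{d-1}$ be the direction of the vector
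\[ \chi(s)\,\phi(x,y)+s\,\mathbf e,\qquad s=t(\rho(y)-\rho(x)). \]
This vector is nonzero, because $\phi=\pm\mathbf e$ implies $\pm s\geq 0$. Indeed, $u_0$ and its limit $x_1/|x|$ are nondecreasing in the direction $\mathbf e$, and $\rho$ takes its extreme values at $\pm\mathbf e\in S^{d-1}$.

The form $\varpi=\psi_1^*\Vol$ is closed, equals $\Vol$ on $\partial_{12}$, and is multiplied by $(-1)^d$ when the two points are exchanged. Moreover
\begin{equation}\label{eq:range}
\varpi=0\quad\mbox{where }|\rho(x)-\rho(y)|\geq 1.
\end{equation}
On $\partial_{1\infty}$ we have $\phi(x,y)=-x$. So there $\varpi$ is the pullback by $(x,y)\mapsto(x,u_0(y))$ of a closed form $\nu$ on $S^{d-1}\times\R$, defined by the same formula.

\begin{Def}\label{def:system}
Fix a framing $\tau_0$ of $W$, an element $c=\sum c'\otimes c''$ of $H\otimes H$, and a form $\omega_\infty$ on $\partial_{12\infty}$. Let $\tau$ be a family of framings over $B$ that equals $\tau_0$ outside a compact set. A \emph{propagator system} for $\tau$ consists of the following smooth data.
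\begin{enumerate}
\item A function $u$ on $B\times\bW$ that equals $u_0$ on $B\times\partial\bW$.
\item Closed forms $\alpha_a$ on $B\times\bW$ of degree $\deg a$, linear in $a\in H$, that vanish on $B\times\partial\bW$.
\item $(d-1)$-forms $\omega$ on $B\times\bConf_2(W)$ and $\beta$ on $B\times\bW$. The exchange of the two points multiplies $\omega$ by $(-1)^d$, and
\[ \begin{array}{ll}
d\omega=\sum p_1^*\alpha_{c'}\wedge p_2^*\alpha_{c''},\quad & \omega|_{\partial_{12}}=\tau^*\Vol+\beta,\\[1mm]
\omega|_{\partial_{1\infty}}=(\mathrm{id}\times u)^*\nu, & \omega|_{\partial_{12\infty}}=\omega_\infty.
\end{array} \]
\end{enumerate}
The same definition applies to framed $W$-bundles that are trivialized near infinity.
\end{Def}

Let $\calK$ be the complex of smooth forms on $\bConf_2(W)$ that vanish on the faces at infinity and whose restriction to $\partial_{12}$ is pulled back from $\bW$. It is an extension of the forms on $(\bW,\partial\bW)$ by the forms that vanish on all faces. The map $\bConf_2(W)\to\bW^2$ is proper. So by Proposition~\ref{prop:tame}(2), $\calK$ gives a fine resolution on $\bW^2$ of the constant sheaf of $W^2$, extended by zero. Hence $H^*(\calK)=H^*_c(W^2)$, and likewise with parameters or with supports in $V_+^2$.

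\begin{Lem}\label{lem:base}
One can choose $\tau_0$ (in any homotopy class of oriented framings), $\omega_\infty$ and
\[ c=\sum_{i=1}^g\pm(a_i\otimes b_i\pm b_i\otimes a_i) \]
so that $\tau_0$ is Euclidean where $u_0\leq 1/2$ and has a propagator system with the following properties: $u=u_0$; the form $\alpha_a$ represents $a$; all $\alpha_a$ and $\beta$ are supported in $V_+$; and $\omega=\varpi$ outside $V_+^2$.
\end{Lem}
\begin{proof}
The manifold $W$ is open and stably parallelizable, hence parallelizable. We make the framing Euclidean on the contractible set $\{u_0\leq 1/2\}$, and take $\alpha_a$ with support in $W_0$. By (\ref{eq:range}), $\varpi$ makes sense on $\bConf_2(W)$ outside $\{\rho\geq M-1\}^2$.

On $\partial_{12}\cap\partial_{12\infty}=\partial\bW\times S^{d-1}$, the closed form $\tau_0^*\Vol-\Vol$ has compact support over the open disk $\partial\bW\cap\{\rho>M-1\}$. By the K\"unneth formula it equals $d\mu-\beta_\infty$, where $\beta_\infty$ comes from $\partial\bW$ and both $\mu$ and $\beta_\infty$ have such supports. Extend $\mu$ over $\partial_{12\infty}$ with a cutoff function, symmetrize, and put $\omega_\infty=\varpi+d\mu$. Extend $\beta_\infty$ to a form $\beta'$ with support in $\{\rho>M-1\}$.

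The boundary values in Definition~\ref{def:system}, with $\beta'$ for $\beta$, now agree at the corners. Let $\omega'$ be an extension of them that equals $\varpi$ outside a compact subset of $V_+^2$. Then $d\omega'$ is a cocycle of $\calK$ with support in $V_+^2$. Its class $c$ lies in $H^d_c((V_+\cap W)^2)$, which is the degree $d$ part of $H\otimes H$. By the Stokes theorem, $c$ evaluates on the product of two transversal cycles to their intersection number, up to sign. So $c$ has the stated form. Subtract from $\omega'$ a primitive of $d\omega'-\sum p_1^*\alpha_{c'}\wedge p_2^*\alpha_{c''}$ that lies in $\calK$ and has support in $V_+^2$, and symmetrize.
\end{proof}

We fix these choices, and call this system the \emph{base system}.

\begin{Lem}\label{lem:extend}
Let $\tau$ be a family of framings over $\Delta^r$. A propagator system over a horn extends over $\Delta^r$. So does one over $\partial\Delta^r$ if $r\geq 3$, or if $r=2$ and $d$ is even. For $r=1$ and $d$ even, it extends if and only if the maps $a\mapsto[\alpha_a]\in H^*_c(W)$ at the two ends agree.
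\end{Lem}
\begin{proof}
Extend $u$, then $\alpha$, and then $\beta$ and $\omega$ with the required boundary values. The error in the equation for $d\omega$ is a cocycle of $\calK$ with parameters, which we remove as in the last proof. For a horn the obstruction groups are zero. For $\partial\Delta^r$ they are $H_c^{\deg a+1-r}(W)$ for $\alpha_a$ and $H_c^{d-r}(W^2)$ for $\omega$. The result follows since $H^i_c(W)=0$ for $i<p$.
\end{proof}

\subsection{Algebras of graphs}\label{ss:algebras}
A \emph{graph on $S$} has the elements of $S$ as \emph{external} vertices, and a finite set $T$ of unlabelled \emph{internal} vertices. It may be disconnected, and it may have multiple edges and self-loops. Each vertex carries finitely many \emph{decorations}, which are elements of $H$. Decorations count towards the valence. Internal vertices must have valence at least 3.

Let $\calD(S)$ be the vector space spanned by these graphs, multilinearly in the decorations. Edges have degree $d-1$, internal vertices have degree $-d$, and decorations have their degree in $H$. Reordering these objects gives the Koszul sign, and reversing an edge gives $(-1)^d$. In particular, multiple edges give zero for even $d$, and self-loops give zero for odd $d$. The product is the union along $S$. The differential is $\delta=\dcon+\dcut$. Here $\dcon$ contracts in turn each edge that has an internal endpoint and is not a self-loop. The operator $\dcut$ replaces each edge in turn by decorations $\sum c'\otimes c''$ at its ends.

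The cdga $\calD(S)$ is freely generated by the nonzero graphs that are not products, with decorations in the basis $a_i,b_i$. We call these graphs \emph{generators}. A generator is \emph{vacuum} if nothing is attached to $S$. The undecorated vacuum generators without self-loops, with the differential $\dcon$, span $\calG$.

A \emph{hairy graph} is a generator $\Gamma$ of some $\calD(L)$ in which all external vertices have valence one. We allow $L=\emptyset$. Edges joining $L$ to internal vertices are \emph{hairs}. Isomorphisms of hairy graphs may permute $L$. A map $\lambda\colon L\to S$ gives an element $\Gamma_\lambda\in\calD(S)$. Every generator arises in this way, with $\Gamma$ unique and $\lambda$ unique up to $\Aut\,\Gamma$. The only hairy graphs without internal vertices are a single edge and a single decoration.

Let $\Gamma$ be a hairy graph with $v\geq 1$ internal vertices, $v+k$ edges between internal vertices, and $m$ decorations. Then $k\geq -1$, and the valence condition gives $v\leq 2k+m+|L|$. Therefore
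\begin{equation}\label{eq:degree}
\begin{split}
\deg\Gamma&\geq (d-3)k+(d-2)|L|+(p-1)m,\\
\deg\Gamma-q|L|&\geq (d-3)k+|L|+m.
\end{split}
\end{equation}
It follows that every generator has degree at least 2. It also follows that only finitely many hairy graphs have $\deg\Gamma-q|L|$ below a given bound.

Let $A\subset S$ with $|A|\geq 2$. For an undecorated graph $\Gamma'$ with vertex set $A\sqcup T'$, without self-loops and with arbitrary valences, let $I_0(\Gamma')\in\Otm^*(\bConf_A^*)$ be Kontsevich's integral. Thus $I_0(\Gamma')$ is the integral along $\bConf^*_{A\sqcup T'}\to\bConf^*_A$ of the product of the pullbacks of $\Vol$ for the edges. We recall its properties from \cite{Ko1,Ko2} and \cite[Ch.~9]{LV}. The proofs apply to tame forms by Proposition~\ref{prop:tame}.
\begin{enumerate}
\item[(K1)] $I_0$ is multiplicative. It vanishes if $T'\neq\emptyset$ and at most one vertex of $A$ meets an edge.
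\item[(K2)] $dI_0(\Gamma')=\sum\pm I_0(\Gamma'/\ve)$. The sum is over the edges $\ve$ that have an internal endpoint but no univalent internal endpoint. Graphs with self-loops count as zero.
\item[(K3)] If $|A|\geq 3$ and $T'=\emptyset$, then the integral of $I_0(\Gamma')$ over $\bConf_A^*$ is zero.
\end{enumerate}
Following \cite{CW}, we define
\[ \Delta_A\colon\calD(S)\to\calD(S/A)\otimes\Otm^*(\bConf^*_A),\qquad \Delta_A\Gamma=\sum_{\Gamma'}\pm\,\Gamma/\Gamma'\otimes I_0(\Gamma'). \]
Here $\Gamma'$ runs over the subgraphs of the above kind, with $T'\subset T$. They need not be full subgraphs. The decorations and the omitted edges stay at the collapsed vertex of $\Gamma/\Gamma'$.

By (K1), $\Delta_A$ is multiplicative and is compatible with adding isolated external vertices. It commutes with $\dcut$. It is a chain map by (K2): the terms of $\Delta_A\dcon\Gamma$ that (K2) omits are those in which $\dcon$ contracts an edge at the collapsed vertex of $\Gamma/\Gamma'$. It is also \emph{coassociative}. By this we mean that $\Delta_A$ and $\Delta_{A'}$ commute for disjoint $A,A'$, and that for $A\subsetneq A'$ the restriction of $\Delta_{A'}$ to $\partial_A\subset\bConf^*_{A'}$ is $(\Delta_{A'/A}\otimes 1)\Delta_A$. The latter follows from Proposition~\ref{prop:tame}(3). Finally,
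\begin{equation}\label{eq:leading}
\Delta_A\Gamma=\Gamma/A\otimes 1+(\mbox{terms whose first factor has fewer edges}).
\end{equation}
If $\Gamma$ is a generator with internal vertices, these first factors also have fewer internal vertices.

\subsection{The integrals}
Take a propagator system over $B$ and a graph $\Gamma$ on $S$. Assign $\beta$ to each self-loop, $\omega$ to each other edge, and $\alpha_a$ to each decoration $a$. Let $I_S(\Gamma)$ be the integral of the product of these forms along $\bConf_{S\sqcup T}(W)\to\bConf_S(W)$.

\begin{Prop}\label{prop:integral}
The maps $I_S\colon\calD(S)\to\Otm^*(B\times\bConf_S(W))$ are cdga maps, natural for injections of finite sets. For $A\subset S$ we have $I_S(\Gamma)|_{\partial_A}=(I_{S/A}\otimes 1)\Delta_A\Gamma$.
\end{Prop}
\begin{proof}
Naturality and multiplicativity follow from the Fubini theorem. The last formula follows from Proposition~\ref{prop:tame}(3) by expanding $\omega=\tau^*\Vol+\beta$ on each edge whose ends collide.

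In the Stokes formula for $dI_S(\Gamma)$, the differential of the integrand gives $\dcut$. The fiberwise boundary consists of the faces $\partial_A$ for which $A$ has at most one element outside $T$. Suppose $\infty\notin A$. The faces with $|A|=2$ give $\dcon$, and the others give zero by (K3).

Suppose $A=T'\sqcup\{\infty\}$. The factor $\bConf^*_A$ has dimension $d|T'|-1$. The integrand vanishes if a vertex of $T'$ is decorated, so assume that none is. The form of an edge with both ends in $T'$ is pulled back from $\bConf_A^*$. The form of an edge with exactly one end in $T'$ is pulled back from $S^{d-1}\times\R$, so it has degree at least $d-2\geq(d-1)/2$ along $\bConf^*_A$. Thus the degree of the integrand along $\bConf_A^*$ is at least
\begin{equation}\label{eq:infinity}
\tfrac{3}{2}(d-1)|T'|>d|T'|=\dim\bConf^*_A+1.
\end{equation}
Hence the integrand vanishes on this face.
\end{proof}

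Let $\bcalD(S)$ be the quotient of $\calD(S)$ by the ideal of the vacuum generators. By (\ref{eq:degree}) it is a simply connected Sullivan algebra of finite type. Let $J$ be the span of the undecorated non-vacuum generators of $\calD(\{0\})$, with the linear part of $\dcon$ as differential.

\begin{Lem}\label{lem:model}
\begin{enumerate}
\item For the base system, $I_S$ induces a quasi-isomorphism $\bcalD(S)\to\Omega^*(C_S(W))$.
\item The complex $J$ is acyclic.
\end{enumerate}
\end{Lem}
\begin{proof}
The argument is that of \cite{LV,CW}. For $B$ a point, $I_S$ vanishes on vacuum generators because they have positive degree. We use induction on $|S|$. Write $S=S'\sqcup\{s\}$. Let $E$ be the span of $1$, the single decorations at $s$, and the single edges from $s$ to $S'$. Then $\bcalD(S')\otimes E$ is a subcomplex of $\bcalD(S)$. The quotient is spanned by two kinds of graphs: those in which $s$ is univalent and is joined to an internal vertex, and those in which $s$ has valence at least 2. The second kind span a subcomplex. Contracting the edge at $s$ is a bijection from the first kind to the second. So the quotient is acyclic.

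The fiber of $C_S(W)\to C_{S'}(W)$ is $W$ with $|S'|$ punctures. The forms $I_S(E)$ restrict to closed forms on the fiber, and this identifies $E$ with its cohomology. Now (1) follows from the induction hypothesis by comparison with the Serre spectral sequence.

The same bijection shows that the free algebra on $J$, with the differential $\dcon$, has cohomology $\R$. It is a Sullivan algebra, so its complex of indecomposables is acyclic.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Moduli spaces and spaces of forms}\label{s:spaces}

Throughout, $U\subset W$ is a compact submanifold of codimension 0. It may be empty or have corners. We assume that it has a handle decomposition with indices at most $q$. Let $\bConf_S(U)\subset\bConf_S(W)$ be the preimage of $(\Int U)^S$.

\subsection{The moduli space $\calM(U)$}
Let $\calS(U)$ be the simplicial set whose $r$-simplices are the smooth families over $\Delta^r$ of the following data: a framing $\tau$ equal to $\tau_0$ outside a compact set, a propagator system for $\tau$, and an embedding $\varphi\colon U\to W$ with $\varphi^*\tau=\tau_0$. Let $\calM(U)$ be its homotopy quotient by the simplicial group of compactly supported diffeomorphisms of $W$. The base system and the inclusion give a basepoint.

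Let $F(U)$ be the homotopy fiber of $\calM(U)\to\calM(\emptyset)$, or equivalently of $\calS(U)\to\calS(\emptyset)$. The map $(\tau,\varphi)\mapsto\varphi^*\tau$ on arbitrary pairs is a fibration. So is the map that forgets the propagator system, by Lemma~\ref{lem:extend}. Hence, naturally in $U$,
\begin{equation}\label{eq:F}
F(U)\simeq\mathrm{hofib}\bigl(\Emb(U,W)\to\Map(U,GL_d(\R))\bigr).
\end{equation}

\begin{Lem}\label{lem:disk}
For $j\geq 3$, replacing $D\subset W$ by a framed disk bundle gives an isomorphism $\pi^\R_j\wBDiff(D^d,\partial)\cong\pi_j^\R\calM(W_0)$.
\end{Lem}
\begin{proof}
By Lemma~\ref{lem:extend}, omitting the propagator systems does not change $\pi_j$ for $j\geq 3$. By isotopy extension, the base component of the resulting space is the framed classifying space $\wBDiff(Y,\partial;\tau_0)$ of a large round annulus $Y\subset\R^d$ around $W_0$. We regard $D$ as the complement in $Y$ of a thickened radial arc with direction $x_0$.

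The homotopy fiber of $\wBDiff(D,\partial)\to\wBDiff(Y,\partial;\tau_0)$ is, on base components, that of the map
\[ \Diff(Y,\partial)/\Diff(D,\partial)\to\Omega SO_d \]
which records the transported framing along the arc. The fiber sequence $\Diff(Y,\partial)\to\Diff(D^d,\partial)\to SO_d$ identifies the source with $\Omega SO_d$, where a loop $\gamma$ acts by $(x,t)\mapsto(\gamma(t)x,t)$. Let $\sigma\colon S^{d-1}\to SO_d$ represent the matrix of $\tau_0$ on $Y$, and put $\mathrm{ev}(\gamma)=\gamma x_0$. Then our map is obtained by looping $\gamma\mapsto\sigma(\gamma x_0)^{-1}\gamma$. So it induces $1-\sigma_*\mathrm{ev}_*$ on $\pi_*^\R SO_d$.

For odd $d$ the map $\sigma$ is rationally trivial. For even $d$, the map $\sigma_*\mathrm{ev}_*$ has rank at most one, and its trace is the degree of $\mathrm{ev}\circ\sigma$. By the Poincar\'e--Hopf theorem this degree is $1-\chi(W_0)=\pm2g\neq 1$. In both cases $1-\sigma_*\mathrm{ev}_*$ is invertible.
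\end{proof}

\subsection{The space $\calN(U)$}

\begin{Def}\label{def:N}
An $r$-simplex of $\calN(U)$ is a family of cdga maps
\[ f_S\colon\calD(S)\to\Otm^*(\Delta^r\times\bConf_S(U)) \]
that is natural for injections of finite sets and satisfies
\begin{equation}\label{eq:boundary}
f_S(\Gamma)|_{\partial_A}=(f_{S/A}\otimes 1)\Delta_A\Gamma\qquad(A\subset S,\ |A|\geq 2).
\end{equation}
\end{Def}

By Proposition~\ref{prop:integral}, $f_S=\varphi^*I_S$ defines a map $\calS(U)\to\calN(U)$. It is invariant under diffeomorphisms of $W$, so it gives a map
\[ \Phi\colon\calM(U)\to\calN(U), \]
natural in $U$. The image $f^0$ of the basepoint is the basepoint of $\calN(U)$. Note that $\calN(\emptyset)=\langle\calD(\emptyset)\rangle$. Let $G(U)$ be the homotopy fiber of $\calN(U)\to\calN(\emptyset)$.

\subsection{Linearization}
Let $\Der(U)$ be the chain complex of the natural families of $f^0$-derivations $\theta_S\colon\calD(S)\to\Otm^*(\bConf_S(U))$ that satisfy (\ref{eq:boundary}). An element of degree $j$ lowers degrees by $j$, and $\partial\theta=d\theta-(-1)^j\theta\delta$.

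For a finite set $L$, let $\calK_L(U)$ be the following complex. An element is a family of forms $\eta_P\in\Otm^*(\bConf_P(U))$, indexed by the quotient sets $P$ of $L$, such that $\eta_P|_{\partial_A}$ is the pullback of $\eta_{P/A}$ for all $A$. We filter it by $|P|$. By Proposition~\ref{prop:tame}(2), the graded pieces are the complexes of forms on $\bConf_P(U)$ that vanish on all faces. As sheaves on $(\Int U)^L$, they are fine resolutions of the constant sheaves of the diagonal strata $C_P(\Int U)$, extended by zero. Hence the natural map
\[ \Omega^*((\Int U)^L)\to\calK_L(U) \]
is a quasi-isomorphism. The same holds with parameters. For a hairy graph $\Gamma$ on $L$ put $\calK_\Gamma(U)=\Hom_{\Aut\,\Gamma}(\R\Gamma,\calK_L(U))$, where $\Aut\,\Gamma$ acts on $\R\Gamma$ by signs. Then $H_j(\calK_\Gamma(U))$ is a natural summand of $H^{\deg\Gamma-j}(U^L)$. In particular
\begin{equation}\label{eq:conn}
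H_j(\calK_\Gamma(U))=0\quad\mbox{for }j<\deg\Gamma-q|L|.
\end{equation}

A set $\calC$ of hairy graphs is \emph{closed} if the subalgebras of the $\calD(S)$ generated by the $\Gamma_\lambda$ with $\Gamma\in\calC$ are preserved by $\delta$ and by all $\Delta_A$. Examples are the vacuum graphs, and the graphs with at most $N$ edges. We define $\calN_\calC(U)$ and $\Der_\calC(U)$ by using these subalgebras.

\begin{Lem}\label{lem:linear}
Let $\calC\subset\calC'$ be closed.
\begin{enumerate}
\item $\Der_{\calC'}(U)\to\Der_\calC(U)$ is onto. Its kernel has a complete filtration by the number of edges, with associated graded $\prod_{\Gamma\in\calC'-\calC}\calK_\Gamma(U)$.
\item $\calN_{\calC'}(U)\to\calN_\calC(U)$ is a Kan fibration.
\item The double loop space of $\calN_\calC(U)$ is weakly equivalent to that of the Eilenberg--MacLane space of the chain complex $\Der_\calC(U)$, naturally in $U$ and $\calC$. In particular $\pi_j\calN_\calC(U)=H_j(\Der_\calC(U))$ for $j\geq 2$.
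\end{enumerate}
\end{Lem}
\begin{proof}
We adjoin the graphs of $\calC'-\calC$ in the order of their numbers of edges. Since $\delta$ lowers this number, and by (\ref{eq:leading}), graphs with equally many edges can be treated independently.

To define $f$ or $\theta$ on all $\Gamma_\lambda$ amounts to giving its values $\eta_P$ on the quotients $\Gamma_P$, invariantly under $\Aut\,\Gamma$. By (\ref{eq:leading}), condition (\ref{eq:boundary}) says that $\eta_P|_{\partial_A}-\eta_{P/A}$ is a form that is already known. By coassociativity the prescribed values agree at the corners. So we can find the $\eta_P$ by induction on $|P|$, using Proposition~\ref{prop:tame}(2), and then average over $\Aut\,\Gamma$. Values given over a horn $\Lambda\subset\Delta^r$ can be kept. Two solutions differ by an element of $\calK_\Gamma(U)$. This proves (1).

For (2), the forms $d\eta_P-f(\delta\Gamma_P)$ make up a cocycle of $\calK_\Gamma(U)$ with parameters in $(\Delta^r,\Lambda)$. This relative complex is acyclic, so we can correct the $\eta_P$.

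For (3), let $\calL_\calC$ be the simplicial vector space of the degree 1 cycles of $\Der_\calC(U)$ with parameters in $\Delta^\bullet$. The complexes with parameters satisfy the extension property and the Poincar\'e lemma. So, as in the simplicial de Rham theorem, integration over simplices identifies $\calL_\calC$ with the loop space of the Eilenberg--MacLane space of $\Der_\calC(U)$. With $t$ the loop coordinate, the formula
\begin{equation}\label{eq:linear}
\theta\mapsto f^0+dt\wedge\theta
\end{equation}
defines a natural map $\calL_\calC\to\Omega\calN_\calC(U)$. Both sides are limits of towers of fibrations, indexed by the number of edges. Let $Z_i$ be the simplicial vector space of the degree $i$ cycles of $\prod_\Gamma\calK_\Gamma(U)$ with parameters, where $\Gamma$ runs over one step of the tower. On the fibers our map is $dt\wedge\colon Z_1\to\Omega Z_0$, which is a weak equivalence. By induction on the steps and passage to the limit, $\Omega\calL_\calC\to\Omega^2\calN_\calC(U)$ is a weak equivalence.
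\end{proof}

By (\ref{eq:degree}) and (\ref{eq:conn}), only finitely many $\calK_\Gamma(U)$ have homology below a given degree. So the spectral sequences of the filtrations by closed sets used below converge. By Lemma~\ref{lem:linear}(3), the groups $\pi_j$, $j\geq 2$, of the $G(U)$ and of their homotopy limits are real vector spaces, and the maps in their exact sequences are linear.

For $\gamma\in\GC$, let $\iota\gamma$ be the derivation that takes the constant value $\gamma(\Gamma)$ on the generators $\Gamma$ of $\calG$, and that vanishes on all other generators. A generator of $\calG$ never occurs as a factor in $\delta\Gamma$ or $\Delta_A\Gamma$ for a generator $\Gamma$ outside $\calG$, nor in $\dcut\Gamma$ for any generator. Hence we obtain a chain map
\[ \iota\colon\GC\to\Der(U). \]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Proof of the main theorem}\label{s:main}

\subsection{The four propositions}

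\begin{Prop}[Proof in \S\ref{s:comparison}]\label{prop:comparison}
For $j\geq 2$, $\Phi$ induces an isomorphism $\pi_j^\R F(U)\to\pi_jG(U)$.
\end{Prop}

\begin{Prop}[Proof in \S\ref{s:normalization}]\label{prop:normalization}
Let $j\geq 3$, and let the number $M$ of \S\ref{ss:propagator} be large enough in terms of $j$. Then the composition
\[ \pi_j^\R\wBDiff(D^d,\partial)\cong\pi_j^\R\calM(W_0)\stackrel{\Phi}{\longrightarrow}\pi_j\calN(W_0)=H_j(\Der(W_0)) \]
is $\pm\iota_*\circ Z$.
\end{Prop}

\begin{Prop}[Proof in \S\ref{ss:injective}]\label{prop:injective}
The map $\iota_*\colon H_*(\GC)\to H_*(\Der(W_0))$ is injective.
\end{Prop}

The \emph{weight} of a graph in $\calD(\emptyset)$ is the sum of $(\mbox{valence})-2$ over its vertices. The differential preserves the weight and lowers the number of edges by one. Let $\kappa(v_1,\ldots,v_r)$, $r\geq 3$, be the single vertex with decorations $v_1,\ldots,v_r$. Let $R_g$ be the part of the cohomology of $\calD(\emptyset)$ with no edges. It is the algebra generated by these multilinear graded symmetric symbols, with the relations given by the graphs with one edge:
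\begin{equation}\label{eq:relations}
\sum\kappa(\vec v,c')\,\kappa(c'',\vec w)=\pm\kappa(\vec v,\vec w),\qquad\sum\kappa(\vec v,c',c'')=0.
\end{equation}

\begin{Prop}[Proof in \S\ref{ss:vacuum}]\label{prop:vacuum}
If $g\geq\binom{3w}{2}$, then the projection $\calD(\emptyset)\to R_g$ is a quasi-isomorphism in weights at most $w$.
\end{Prop}

\subsection{Surjectivity}

\begin{Lem}\label{lem:dies}
For $g$ large in terms of $j$, the map $\iota_*\colon H_j(\GC)\to H_j(\Der(\emptyset))$ is zero.
\end{Lem}
\begin{proof}
The complex $\Der(\emptyset)$ is dual to the indecomposables of $\calD(\emptyset)$. In the range of Proposition~\ref{prop:vacuum}, $\calD(\emptyset)$ is a free resolution of $R_g$, with the number $e$ of edges as homological degree. So its indecomposables compute the Harrison homology of $R_g$. In degree $e$ this is a subquotient of the $(e+1)$-st tensor power of the augmentation ideal. That ideal has positive weights, so the homology of weight $w$ is zero for $e\geq w$.

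A graph with invariants $(k,\ell)$ has $w=2k$ and $e=3k-\ell$. If $P_kH_\ell(\calG)\neq 0$, then $\ell\leq k$. This follows from (\ref{eq:vanishing}) for $k\geq 2$, and from $\ell=2k-v$ for $k=1$. Thus $e\geq w$.
\end{proof}

For $j\geq 3$, and with $F=F(W_0)$ and $G=G(W_0)$, the map $\Phi$ gives a commutative diagram with exact rows:
\begin{equation}\label{eq:ladder}
\vcenter{\xymatrix@C=4mm{
\pi^\R_{j+1}\calM(\emptyset)\ar[r]\ar[d] & \pi_j^\R F\ar[r]\ar[d]^-{\cong} & \pi_j^\R\calM(W_0)\ar[r]\ar[d] & \pi_j^\R\calM(\emptyset)\ar[r]\ar[d] & \pi^\R_{j-1}F\ar[d]^-{\cong}\\
\pi_{j+1}\calN(\emptyset)\ar[r] & \pi_jG\ar[r] & \pi_j\calN(W_0)\ar[r] & \pi_j\calN(\emptyset)\ar[r] & \pi_{j-1}G
}}
\end{equation}
The two isomorphisms are those of Proposition~\ref{prop:comparison}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The complex $\GC$ is zero below degree $d-3$, so we may assume $j\geq 3$. Take $g$ and $M$ large, and let $\gamma\in H_j(\GC)$. By Lemma~\ref{lem:dies}, the class $\iota_*\gamma\in\pi_j\calN(W_0)$ comes from $\pi_jG$, and hence from $\pi_j^\R F$. So it is the image of some $\xi\in\pi_j^\R\calM(W_0)$. Proposition~\ref{prop:normalization} gives $\iota_*Z(\xi)=\pm\iota_*\gamma$. By Proposition~\ref{prop:injective}, $Z(\xi)=\pm\gamma$.
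\end{proof}

\subsection{The kernel in even dimensions}
Let $d=2n$. The \emph{framed Torelli space} $\mathcal T_g$ is the covering space of a component of the framed classifying space of $D^{2n}\#(S^n\times S^n)^{\# g}$ that corresponds to the kernel of the action on $H$. In the universal bundle over $\mathcal T_g$, each $v\in H$ extends uniquely to a class relative to the fiberwise boundary. The twisted Miller--Morita--Mumford class $\kappa(v_1,\ldots,v_r)$ is the fiber integral of the product of these extensions.

\begin{Thm}[{Kupers--Randal-Williams \cite[\S 4]{KRW1}; see also \cite[Theorem~5.2]{KRW2} and \cite{RW}}]\label{thm:KRW}
Let $2n\geq 6$ and let $g$ be large. There is a fibration sequence $X_1(g)\to\mathcal T_g\to X_0$ with the following properties.
\begin{enumerate}
\item $X_0$ is a loop space. Its rational cohomology is an exterior algebra with one generator in each positive degree of the form $4i-2n-1$.
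\item $X_1(g)$ is nilpotent and of finite type. In a range of degrees that tends to infinity with $g$, its cohomology algebra is generated by the classes $\kappa(v_1,\ldots,v_r)$ with $r\geq 3$. The only relations are multilinearity, graded symmetry and the contraction relations (\ref{eq:relations}).
\end{enumerate}
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
If $j\leq d-4$, then $H_j(\GC)=0$. In this case $j\leq 2d-10$, and $\pi_j^\R B\Diff(D^d,\partial)=0$ by \cite[Theorem~A]{KRW1}. So let $j\geq d-3$. Since $\pi_i^\R SO_d=0$ for $i>2d-5$, forgetting the framing is an isomorphism on $\pi_j^\R$. It remains to compute the kernel of $Z$.

By Lemma~\ref{lem:extend}, the base component of $\calM(\emptyset)$ is $\mathcal T_g$. The map $\Phi$ is adjoint to a cdga map from $\calD(\emptyset)$ to the simplicial de Rham algebra of $\mathcal T_g$. It sends the graph $\kappa(v_1,\ldots,v_r)$ to a representative of the class with the same name. By (\ref{eq:degree}), bounded degrees involve only bounded weights, independently of $g$. So by Proposition~\ref{prop:vacuum} and Theorem~\ref{thm:KRW}(2), $\calD(\emptyset)$ is a Sullivan model of $X_1(g)$ in a range that tends to infinity with $g$. For large $g$ and $i=j,j+1$, the composition
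\[ \pi_i^\R X_1(g)\to\pi_i^\R\calM(\emptyset)\to\pi_i\calN(\emptyset) \]
is therefore an isomorphism, and the same holds for $i=j-1$. It follows that the first and fourth vertical maps in (\ref{eq:ladder}) are onto, and that the kernel of the fourth is isomorphic to $\pi_j^\R X_0$.

A diagram chase in (\ref{eq:ladder}) now shows that the kernel of the third vertical map is carried isomorphically to the kernel of the fourth. By Propositions~\ref{prop:normalization} and \ref{prop:injective}, the kernel of the third is $\mathrm{Ker}\,Z$. Hence $\mathrm{Ker}\,Z\cong\pi_j^\R X_0$. This group is $\R$ if $j\equiv d-1$ mod $4$, and is zero otherwise.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Comparison with embedding spaces: Proof of Proposition~\ref{prop:comparison}}\label{s:comparison}

\subsection{Step 1: Unions of disks}
Let $U$ be a disjoint union of disks indexed by $S$. Evaluating $f_S$ at the configuration of their centers gives a map $\calN(U)\to\langle\calD(S)\rangle$ over $\langle\calD(\emptyset)\rangle$. We filter both complexes of derivations by the number of edges. On the graded pieces the map is induced by the evaluation $\calK_L(U)\to\Map(S^L,\R)$, which is a quasi-isomorphism. The linearization (\ref{eq:linear}) applies equally to $\langle\calD(S)\rangle$. So the map of fibers $G(U)\to\langle\bcalD(S)\rangle$ is an isomorphism on $\pi_j$ for $j\geq 2$.

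By (\ref{eq:F}), evaluation at the centers is also a weak equivalence $\calS(U)\to\calS(\emptyset)\times C_S(W)$. The map $\calS(U)\to\langle\calD(S)\rangle$ factors through it. So the map in the proposition is identified with the map
\[ \pi_j^\R C_S(W)\to\pi_j\langle\bcalD(S)\rangle \]
induced by $I_S$. The space $C_S(W)$ is simply connected and of finite type. By Lemma~\ref{lem:model}(1) and Sullivan's theorem (\cite[\S 15]{FHT}), this map is an isomorphism.

\subsection{Step 2: Cubes of handles}
Let $U$ be obtained from $U'$ by attaching disjoint handles $Q_1,\ldots,Q_r$ of index at most $q$, where $r\geq 2$ and $U'$ also has handles of index at most $q$. For $R\subset\{1,\ldots,r\}$, let $U_R$ be the union of $U'$ and the $Q_i$ with $i\notin R$.

\begin{Lem}\label{lem:cube}
Let $j\geq 2$. If $r$ is large in terms of $j$ and $d$, then the maps
\[ F(U)\to\mathop{\mathrm{holim}}_{R\neq\emptyset}F(U_R),\qquad G(U)\to\mathop{\mathrm{holim}}_{R\neq\emptyset}G(U_R) \]
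are isomorphisms on $\pi_j$.
\end{Lem}
\begin{proof}
By the theorem of Goodwillie and Klein (\cite{GK}, see also \cite{GW}), the cube $R\mapsto\Emb(U_R,W)$ is $(3-d+r(d-q-2))$-cartesian. Here $d-q-2\geq 1$. The cube $R\mapsto\Map(U_R,GL_d(\R))$ is cartesian. So the statement for $F$ follows from (\ref{eq:F}).

For $G$, by Lemma~\ref{lem:linear} it suffices to bound the homology of the total complex of the cube $R\mapsto\calK_\Gamma(U_R)$, uniformly in $\Gamma$. In degree $i$ this homology is a summand of
\[ H^{\deg\Gamma-i}\Bigl((\Int U)^L,\ \bigcup_{a=1}^r(\Int U_{\{a\}})^L\Bigr). \]
If $|L|<r$, this group is zero, since $|L|$ points cannot meet all $r$ handles. Let $|L|\geq r\geq 3$. The pair has the homotopy type of a CW pair of dimension at most $q|L|$. So the group is zero for $i<\deg\Gamma-q|L|$, and by (\ref{eq:degree}) it is zero for $i<r-d+3$.
\end{proof}

\subsection{Step 3: Induction on handles}
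We follow the induction of \cite{GW}, first on the largest index $i$ of a handle of $U$ and then on the number of $i$-handles. The case $i=0$ is Step 1.

Let $i\geq 1$, and let $D^i\times D^{d-i}$ be an $i$-handle that is attached last. Choose disjoint disks $D_1,\ldots,D_r\subset\Int D^i$ and put $Q_a=D_a\times D^{d-i}$. For $R\neq\emptyset$, the manifold $U_R$ has a handle decomposition in which this $i$-handle is replaced by $|R|-1$ handles of index $i-1$. So the proposition holds for $U_R$, in all degrees $j\geq 2$.

The homotopy limit over $R\neq\emptyset$ is an iterated homotopy pullback. The part of the Mayer--Vietoris sequence that determines $\pi_j$ of a homotopy pullback involves only $\pi_j$ and $\pi_{j+1}$ of the other spaces. By the five lemma, the conclusion of the proposition holds for the map between the two homotopy limits. For a given $j$ we take $r$ large and apply Lemma~\ref{lem:cube}. \qed

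%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Normalization of propagator: Proof of Proposition~\ref{prop:normalization}}\label{s:normalization}

Let $\calC$ be the set of hairy graphs with at most $N$ edges. By (\ref{eq:degree}), (\ref{eq:conn}) and Lemma~\ref{lem:linear}, we can choose $N$, depending only on $j$ and $d$, so that $\pi_j\calN(W_0)\to\pi_j\calN_\calC(W_0)$ is injective. We take $M>2N+4$.

Represent $\xi\in\pi_j\wBDiff(D^d,\partial)$ by a pointed framed disk bundle over $S^j$. Inserting it in place of $D$ gives a framed $\R^d$-bundle $E$ and a framed $W$-bundle $E_W$. Extend $u_0$ over the disk bundle with values less than $-1/2$, keeping it on the base fiber. Then $\rho=0$ on the disk bundle.

\subsection{Step 1: A propagator on $E$}
There is a closed $(-1)^d$-symmetric form $\omega_E$ on the $\bConf_2(\R^d)$-bundle of $E$ with the following properties. It equals $\tau^*\Vol$ on $\partial_{12}$. It equals $\varpi$ on the faces at infinity, outside $V_-^2$, and on the base fiber. Indeed, take any extension of these values that agrees with $\varpi$ outside a compact subset of $V_-^2$. Its differential defines a class of degree $d$ in the compactly supported cohomology of a bundle with fiber $C_2(V_-\cap\R^d)\cong C_2(\R^d)$. This class is zero, because $H_c^i(C_2(\R^d))=0$ for $i\leq d$.

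Let $z(\Gamma)\in\Omega^*(S^j)$ be the integral of $\Gamma\in\calG$ with respect to $\omega_E$. We claim that
\begin{equation}\label{eq:z}
\Gamma\mapsto\int_{S^j}z(\Gamma)\quad\mbox{represents }Z(\xi).
\end{equation}
Over $[0,1]\times S^j$, prescribe $\tau^*\Vol$ on $\partial_{12}$, the pullback of $\Vol$ by $(t,x,y)\mapsto\psi_t(x,y)$ on the faces at infinity, and $\omega_E$ at $t=1$. These values extend to a closed $(-1)^d$-symmetric form, since the relative cohomology is zero. At $t=0$ the extension is a propagator in the sense of \cite[\S 2.4]{Wa3}. The proof of Proposition~\ref{prop:integral} applies to it, because the new direction $dt$ lowers the degree in (\ref{eq:infinity}) by at most one. So the integrals form a chain map $\calG\to\Omega^*([0,1]\times S^j)$, and (\ref{eq:z}) follows.

\subsection{Step 2: A propagator system on $E_W$}
Take $\alpha$ and $\beta$ from the base system. Let $\omega$ be $\omega_E$ on $V_-^2$ and the base propagator elsewhere. These fit together, since both equal $\varpi$ near the frontier of $V_-^2$. By (\ref{eq:range}) and Lemma~\ref{lem:base},
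\[ \omega=0\quad\mbox{where }|\rho(x)-\rho(y)|\geq 2. \]
The same is true of $\omega_E$, of $\varpi$ and of the base propagator. Let $f$ be the resulting family in $\calN(W_0)$ over $S^j$. It represents $\Phi(\xi)$.

\subsection{Step 3: Evaluation}
Let $\Gamma$ be a generator with at most $N$ edges. The integrands of $f(\Gamma)$ and $f^0(\Gamma)$ agree at configurations with no vertex in $V_-$. Consider a configuration that has a vertex in $V_-$ and at which one of the integrands is nonzero. Along each edge $\rho$ changes by less than $2$. Since $M>2N+4$, no vertex of positive valence lies in $V_+$.

But $V_+$ contains $W_0$ and the supports of $\alpha$ and $\beta$. So such configurations exist only if $\Gamma$ is vacuum and has no decorations and no self-loops. In that case the difference of the two integrands is the same as the difference of the integrands for $(E,\omega_E)$ and for the trivial bundle with $\varpi$. The integrals of vacuum generators for a constant family are zero, as their degrees are positive. We conclude that
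\[ f(\Gamma)=z(\Gamma)\ \mbox{ if }\Gamma\in\calG,\qquad f(\Gamma)=f^0(\Gamma)\ \mbox{ otherwise}. \]

The simplices of $\calN_\calC(W_0)$ that agree with $f^0$ on the generators outside $\calG$ form a simplicial vector space. It consists of the chain maps to $\Omega^*(\Delta^\bullet)$ from the part of $\calG$ with at most $N$ edges. Its homotopy classes are determined by integration over $S^j$. By (\ref{eq:linear}), its inclusion induces $\pm\iota_*$ on $\pi_j$. So by (\ref{eq:z}), the classes $\Phi(\xi)$ and $\pm\iota_*Z(\xi)$ agree in $\pi_j\calN_\calC(W_0)$. By the choice of $N$ they agree in $\pi_j\calN(W_0)$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Two computations with graphs}\label{s:graphs}

\subsection{Proof of Proposition~\ref{prop:injective}}\label{ss:injective}
Let $\GC'\subset\Der(W_0)$ be the subcomplex of the derivations supported on undecorated vacuum generators, with self-loops allowed. On nonzero vacuum graphs $\dcon$ preserves the number of self-loops. So $\GC$ is a direct summand of $\GC'$. Let $Q\supset\GC'$ be the subcomplex of the derivations that vanish on the generators without internal vertices.

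\begin{Lem}\label{lem:Q}
We have $H_i(Q/\GC')=0$, unless $d$ is even and $i=d-2$.
\end{Lem}

Assume this for the moment. The quotient $\Der(W_0)/Q$ is built from the complexes $\calK_\Gamma(W_0)$ for the single decorations and the single edge. So its homology lies in degrees at most $d-1$. For odd $d$ the edge is antisymmetric, so the class $1\in H^0(W_0^2)$ does not occur, and the homology lies in degrees at most $q\leq d-3$. Hence $H_i(\Der(W_0)/\GC')=0$ for $i\geq d$ if $d$ is even, and for $i\geq d-2$ if $d$ is odd. The complex $\GC$ starts in degree $2(d-3)\geq d$ if $d$ is even, and in degree $d-3$ if $d$ is odd. So the long exact sequence gives Proposition~\ref{prop:injective}.

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
Neither $\delta$ nor $\Delta_A$ increases the number $t$ of self-loops at internal vertices, or the number $v$ of internal vertices. We filter $Q/\GC'$ by $t$, and it suffices to treat each graded piece $Q_t$. An element of $Q_t$ is represented by a derivation in $Q$ that vanishes on the generators with fewer than $t$ self-loops. Let $F^v\subset Q_t$ consist of those that also vanish on the generators with $t$ self-loops and fewer than $v$ internal vertices.

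Let $J_t^v\subset J$ be spanned by the generators with $t$ self-loops and $v\geq 1$ internal vertices, and put $J_t=\bigoplus_vJ_t^v$. A contraction that moves a self-loop to the external vertex gives a product, with one exception for even $d$. The exception is the graph of degree $d-2$ that consists of one internal vertex, one self-loop and one hair. Together with the self-loop at the external vertex, it spans an acyclic direct summand of $J$. We give $J_t$ the differential of $J$ with this one term omitted. By Lemma~\ref{lem:model}(2), the complexes $J_t$ are acyclic apart from this one class of degree $d-2$. So it suffices to show that the first page of the spectral sequence of the filtration $F^v$ is the dual complex of $J_t$.

\smallskip
\emph{Step 1: The groups.} A functional $\theta_0$ on $J_t^v$ defines an element of $F^v/F^{v+1}$ as follows. On an undecorated generator its value is the constant obtained by merging the external vertices and applying $\theta_0$. On a decorated generator its value is zero. This element is a cycle, since cutting an edge leaves a decoration on an internal vertex. We claim that $(J_t^v)^*\to F^v/F^{v+1}$ is a quasi-isomorphism.

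Filter further by the number of edges between internal vertices. The differential that remains is the de Rham differential together with the cutting of hairs. Call a hair or a decoration a \emph{leg}. The complex splits according to the graph with legs obtained by forgetting which legs are hairs and what the decorations are. The graphs with no legs have been removed with $\GC'$. By the K\"unneth formula, each factor is quasi-isomorphic to the invariants of a finite group in a shifted tensor product over the legs. Each leg contributes the mapping cone of
\[ \Hom(H,\R)\stackrel{c}{\longrightarrow}H\stackrel{\alpha}{\longrightarrow}\Omega^*(\Int W_0). \]
The element $c$ is nondegenerate and $H=\widetilde H^*(W_0)$. So the cohomology of this cone is spanned by the constant function $1$. This proves the claim.

\smallskip
\emph{Step 2: Test cycles.} Let $\Gamma$ be a generator in $J_t^v$. Call an edge of $\Gamma$ \emph{inner} if it joins two distinct internal vertices. Choose a point $x_0\in\Int W_0$. For each inner edge $\ve$ and each $i$, choose a parallel copy $\Sigma_i^\ve\subset\Int W_0$ of the sphere $S^p\times *$ of the $i$-th summand. We take all these spheres disjoint from each other and from $x_0$.

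For an endpoint $y$ of $\ve$, let $l_i^\ve(y)$ stand for a new hair at $y$ whose external vertex is to be integrated over $\Sigma_i^\ve$. If we cut this hair and integrate the decoration left on its external vertex, we get the decoration $\pm b_i$ at $y$. Let $\widetilde\Gamma$ be the formal sum obtained from $\Gamma$ by putting the vertex $0$ at $x_0$ and replacing every inner edge $\ve=(y,y')$ by
\begin{equation}\label{eq:replace}
\ve+\sum_{i=1}^g\bigl(\pm a_i(y)\,l^\ve_i(y')\pm l_i^\ve(y)\,a_i(y')\bigr).
\end{equation}
We choose the signs so that cutting the new hairs cancels cutting $\ve$. For a derivation $\theta$, let $\langle\theta,\widetilde\Gamma\rangle\in\R$ be obtained by applying $\theta$ to each term and integrating over its product of spheres. These products are closed submanifolds of the open configuration spaces.

This pairing is well defined on $Q_t$, and for $\theta\in Q_t$ we have
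\begin{equation}\label{eq:test}
\langle\partial\theta,\widetilde\Gamma\rangle=\pm\langle\theta,\dcon\widetilde\Gamma\rangle.
\end{equation}
Indeed, the term $d\theta$ integrates to zero, so we only have to see that $\dcut$ does not contribute. Since $\theta\in Q$, a decoration $a$ at an external vertex is always evaluated as $\alpha_a$. Hence the cuts of inner edges and of new hairs cancel by (\ref{eq:replace}). Cutting an old hair gives a form of positive degree at the point $x_0$, which is zero. Cutting a self-loop leaves fewer than $t$ self-loops.

The pairing with $\widetilde\Gamma$ vanishes on $F^{v+1}$. By (\ref{eq:test}) it vanishes on $\partial F^v$, since $\dcon\widetilde\Gamma$ has only $v-1$ internal vertices. So it defines a functional on $H_*(F^v/F^{v+1})=(J_t^v)^*$. Every term of $\widetilde\Gamma$ other than $\Gamma$ has a decorated internal vertex. Hence this functional is the evaluation at $\Gamma$.

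\smallskip
\emph{Step 3: The differential.} Let $v\geq 2$, and let $\theta\in F^{v-1}$ be a lift of the cycle given by $\theta_0\in(J_t^{v-1})^*$. On a term of $\dcon\widetilde\Gamma$, the derivation $\theta$ can be nonzero only if all $v-1$ internal vertices lie in a single undecorated factor.

Consider a term of $\widetilde\Gamma$ in which some edge has been replaced. It has decorations. So it can contribute only through the contraction of a hair at a vertex $y$ that carries all the decorations. If this hair is old, the decorations move to $x_0$ and give zero. If it is a new hair $l_i^\ve(y)$, then the other endpoint of $\ve$ is a decorated vertex different from $y$, which is impossible.

So only the term $\Gamma$ contributes. At the point $x_0$, the map $f^0$ vanishes on all generators, so $\theta$ vanishes on products. Thus (\ref{eq:test}) says that $\langle\partial\theta,\widetilde\Gamma\rangle$ is, up to sign, the value of $\theta_0$ on the differential of $\Gamma$ in $J_t$. This identifies the first page with the dual of $J_t$.
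\end{proof}

\subsection{Proof of Proposition~\ref{prop:vacuum}}\label{ss:vacuum}
We must show that there is no homology with a positive number of edges. Filter by the number of vertices, so that only $\dcut$ remains. Fix the vertices and their valences. Let $X$ be the set of the slots at these vertices, each to be filled by a half-edge or a decoration. Then $|X|\leq 3w$. The corresponding summand consists of the coinvariants of a finite group in a complex $K_X$. A basis element of $K_X$ is a set of disjoint pairs in $X$ (the edges), with a label $a_i$ or $b_i$ on each remaining slot. It suffices to treat $K_X$.

Order $X$, and choose distinct indices $i(x,y)\in\{1,\ldots,g\}$ for the pairs $x<y$. We define the score of a basis element as a sum. Each edge scores 2. For each pair $x<y$, the label $a_{i(x,y)}$ at $x$ scores 1, and the label $b_{i(x,y)}$ at $y$ scores 1. All other labels score 0.

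Cutting an edge $\{x<y\}$ does not raise the score. It preserves the score in exactly one term, namely the one with $a_{i(x,y)}$ at $x$ and $b_{i(x,y)}$ at $y$. Call a pair with these two labels \emph{special}. Distinct special pairs are disjoint. So in the associated graded complex for the score, the differential turns an edge into a special pair. Fix the set of the pairs that are edges or special, and fix the remaining labels. The corresponding summand is a tensor product of two-term acyclic complexes, one for each of these pairs. It is acyclic unless there are no such pairs, and in that case it has no edges. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{\bf Tame forms: Proof of Proposition~\ref{prop:tame}}\label{s:tame}

The following is an elementary substitute for Melrose's pushforward theorem (\cite{Me}). Take a chart of $B\times X$ with boundary coordinates $x_1,\ldots,x_n\in[0,1)$ of $X$ and further coordinates $y$, which include those of $B$. Put $s_i=-\log x_i$. We write forms in terms of $ds$ and $dy$, and take derivatives with respect to $s$ and $y$. All estimates are to be uniform on compact subsets of the chart.

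A form \emph{decays in $s_i$} if all derivatives of its coefficients are $O(s_i^{-N})$ for every $N$. A smooth form $\eta$ on $B\times\Int X$ is \emph{tame} if all derivatives of its coefficients are bounded and, for each $i$, both the contraction and the Lie derivative of $\eta$ with respect to $\partial/\partial s_i$ decay in $s_i$. Tame forms make up a cdga that contains the smooth forms. The limit for $s_i\to\infty$ exists and is tame, and it defines the restriction to the face $x_i=0$. By taking geometric means, one sees that a form which decays in two variables separately decays in them jointly.

\subsection{Pullbacks}
Consider a smooth map under which each $x_i$ pulls back to a positive smooth function times a monomial in the boundary coordinates $x'_j$ of the source. Then $s_i=\sum_jm_{ij}s_j'+(\mbox{smooth})$ with $m_{ij}\geq 0$. The field $\partial/\partial s_j'$ maps to $\sum_im_{ij}\,\partial/\partial s_i$, up to terms that decay in $s_j'$. If $m_{ij}>0$, then decay in $s_i$ implies decay in $s'_j$. So such maps preserve tameness. This covers changes of charts and, by \S\ref{ss:push}, the forgetful maps. It proves (1).

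\subsection{Extension and the Poincar\'e lemma}
In a chart, let $r_i$ be the coordinate retractions onto the faces in $Y$. The expression $(1-\prod_i(1-r_i^*))\eta$ depends only on the restrictions of $\eta$ to these faces. It therefore extends any compatible family locally, and a partition of unity gives a global extension.

Integration along a boundary coordinate, starting from its face, is a chain homotopy between the identity and the pullback by the retraction. It preserves tameness, smoothness, and vanishing on faces. So the local complex is acyclic at a point of $Y$. At any other point it reduces to the de Rham complex of an open ball. This proves (2).

\subsection{Pushforwards}\label{ss:push}
It suffices to treat a map $\pi$ that forgets one point $w$. In the charts of \cite{AS}, each face $\partial_A$ has a defining function $x_A$. The size of the cluster $A$ is a positive smooth multiple of $\prod_{A'\supset A}x_{A'}$. Hence $\pi^*x_A$ is a positive smooth multiple of $x_Ax_{A\cup\{w\}}$. Faces that meet have nested or disjoint index sets. So at a given point both factors vanish for at most one $A$. Also, $\pi$ maps each open stratum submersively to an open stratum. Therefore, in suitable local coordinates, $\pi$ is a coordinate projection followed by at most one multiplication $(x_1,x_2)\mapsto x_1x_2$. By a partition of unity we may assume that $\eta$ has compact support in such a chart.

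For a projection, a term that is integrated over $s_i$ contains $ds_i$, and so decays in $s_i$. The assertions then follow by differentiating under the integral sign.

For the multiplication we have $s=s_1+s_2$. Write
\[ \eta=\eta_0+ds_1\wedge\eta_1+ds_2\wedge\eta_2+ds_1\wedge ds_2\wedge\eta_{12}. \]
The fiber integral is a signed sum of
\[ \int_0^s\eta_1(\sigma,s-\sigma)\,d\sigma,\qquad\int_0^s\eta_2(s-\sigma,\sigma)\,d\sigma,\qquad ds\wedge\int_0^s\eta_{12}(\sigma,s-\sigma)\,d\sigma. \]
The form $\eta_i$ decays in $s_i$. The forms $\partial\eta_1/\partial s_2$, $\partial\eta_2/\partial s_1$ and $\eta_{12}$ decay in both variables. So the first two integrals are bounded, and their $s$-derivatives and the third integral decay in $s$. Decay in the other variables is kept. Hence the fiber integral is tame. Its limit for $s\to\infty$ is the signed sum of $\int_0^\infty\eta_1(\sigma,\infty)\,d\sigma$ and $\int_0^\infty\eta_2(\infty,\sigma)\,d\sigma$. These are the fiber integrals over the two faces that lie above $x_1x_2=0$, which gives the restriction formula.

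Over the interior of its target, $\pi$ is a bundle whose fibers are compact manifolds with corners. The Stokes formula follows there by applying the usual one on $\{s_i\leq R\}$ and letting $R\to\infty$. This proves (3). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
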